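\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\title{\bf Stability conditions and three dimensional\\ Calabi-Yau fibre spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\qQ}{\mathcal{Q}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\tT}{\mathcal{T}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\vV}{\mathcal{V}}
\newcommand{\zZ}{\mathcal{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\dR}{\mathbf{R}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
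\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\FM}{FM}
\DeclareMathOperator{\Eq}{Eq}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cl}{cl}
\newcommand{\Mov}{\overline{\mathrm{Mov}}}
\newcommand{\Bigc}{\mathrm{Big}}
\newcommand{\Stabn}{\Stab_{\rm n}}
\newcommand{\Proof}{\noindent\textit{Proof}. }
\newcommand{\Endproof}{\quad$\square$\medskip}
\newcommand{\Step}[2]{\medskip\noindent\textbf{Step #1} \textit{#2}\smallskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\maketitle

\begin{abstract}
We describe the whole space of stability conditions on the derived category of sheaves of dimension at most one on a fibre of a three dimensional Calabi-Yau fibre space. The base may have any dimension, so projective Calabi-Yau 3-folds are included, as well as crepant resolutions. Up to the action of $\CC$, every stability condition lies in the closure of a chamber given by a minimal model and an equivalence. Hence autoequivalences permute the connected components transitively. After normalization, each component is a regular covering of the complement of a hyperplane arrangement in the tube over the reflected movable cone.
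\end{abstract}

\section{Introduction}

Bridgeland~\cite{Br1} attached to a triangulated category a complex manifold, whose points are stability conditions. Toda~\cite{T1} studied this manifold for the complexes supported on the exceptional curves of a three dimensional crepant small resolution, assuming that a hyperplane section pulls back to a smooth surface. He showed that one connected component is divided into chambers, labelled by birational models and Fourier-Mukai transforms, and that after normalization it covers the complement of an affine root arrangement. Hirano and Wemyss~\cite{HW} removed the assumption on the hyperplane section, and also allowed terminal singularities.

In both papers the morphism is birational, it is small, and a single component is described. The aim of this paper is to remove these three restrictions for smooth 3-folds.

\subsection{Calabi-Yau fibre spaces}

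Let $Y=\Spec R$, where $R$ is the henselization of the local ring of a normal complex variety at a closed point $0$. A \textit{Calabi-Yau fibre space} is a projective morphism
$$f\colon X\longrightarrow Y,\qquad f_*\oO_X=\oO_Y,$$
where $X$ is regular of dimension three and $\omega_X\cong\oO_X$. We write $X_0$ for the closed fibre. According as $\dim Y=0,1,2$ or $3$, this is a projective Calabi-Yau 3-fold, a degeneration of K3 or abelian surfaces, a genus one fibration, or a crepant resolution. We do not assume that $f$ is flat or small. Put
$$\dD_{X/Y}=\{E\in D^b(X)\mid \Supp E\subset X_0,\ \dim\Supp E\le1\}.$$
The categories of~\cite{T1} are of this form. Indeed they depend only on the formal neighbourhood of $X_0$, and a small resolution of a complete isolated singularity is algebraizable~\cite{Ar}.

Let $N^1(X/Y)$ and $N_1(X/Y)$ be the real vector spaces of divisors on $X$ and of one-cycles on $X_0$, modulo numerical equivalence. An object $E\in\dD_{X/Y}$ has a cycle class $[E]\in N_1(X/Y)$. The pairs $\cl(E)=([E],\chi(E))$ form a lattice $\Lambda$, and we put $\delta=\cl(\oO_x)$. Let $\Stab(X/Y)$ be the space of stability conditions on $\dD_{X/Y}$ which have the support property with respect to $\Lambda$. The \textit{normalized} ones, those with $Z(\delta)=-1$, form a submanifold $\Stabn(X/Y)$. Their central charges are
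$$Z_{(\beta,\omega)}(E)=-\chi(E)+(\beta+i\omega)\cdot[E],$$
so we have a map $\zZ\colon\Stabn(X/Y)\to N^1(X/Y)_{\CC}$.

\subsection{Viewpoint from string theory}

The objects of $\dD_{X/Y}$ model bound states of D2- and D0-branes. When $\omega$ is ample, $Z_{(\beta,\omega)}$ and the standard t-structure define a stability condition $\sigma_{(\beta,\omega)}$; see~\cite[Lemma 4.1]{T1} and~\cite{T3}. These form the large volume region $U_X\subset\Stabn(X/Y)$. Let $\Stabn^{\circ}(X/Y)$ be the component containing it.

Physics suggests continuing this region across flops and across contractions of divisors to curves, which leads to Morrison's reflected movable cone~\cite{Mo}. One should then delete the loci where a brane becomes massless. For projective $X$, Toda~\cite{T3} showed that the regions of birational models lie in a common component, but did not determine that component. In~\cite{T2} he described a component for a class of flat elliptic fibrations, and for the larger category of all complexes on a fibre of a smooth K3 or abelian fibration.

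\subsection{Viewpoint from minimal model theory}

A \textit{minimal model} of $X$ is a Calabi-Yau fibre space $W\to Y$ with a birational map to $X$ over $Y$. Kawamata~\cite{Ka} showed that the minimal models correspond to the chambers of the movable cone. Toda~\cite[Section 1.3]{T1} proposed that pairs of a minimal model and an equivalence should similarly correspond to chambers in the space of stability conditions.

For this to be a complete picture, there must be no other stability conditions. Results of that kind are known in dimension two, for instance for $A_n$-singularities~\cite{IUU} and, by recent work of Ouchi~\cite{Ou}, for K3 surfaces. Connectedness is too much to ask for 3-folds, as Nordskova~\cite{No} showed for the derived category of a quintic.

\subsection{The main results}

Let $\Eq(X)$ be the set of pairs $(W,\Phi)$, where $W$ is a minimal model and $\Phi\colon\dD_{W/Y}\to\dD_{X/Y}$ is an exact equivalence inducing an isomorphism of the lattices which preserves $\delta$. Such a pair gives an open set
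$$U(W,\Phi)=\Phi_*U_W\subset\Stabn(X/Y),$$
which we call a \textit{chamber}.

\begin{thm}\label{main1}
Let $f\colon X\to Y$ be any Calabi-Yau fibre space. Then $\Stab(X/Y)=\CC\cdot\Stabn(X/Y)$, and
$$\Stabn(X/Y)=\bigcup_{(W,\Phi)\in\Eq(X)}\overline{U}(W,\Phi).$$
Chambers which meet are equal. Every connected component of $\Stabn(X/Y)$ is the image of $\Stabn^{\circ}(X/Y)$ under an autoequivalence of $\dD_{X/Y}$.
\end{thm}

It remains to describe one component. In Section 3 we define an open convex cone $\tT(X/Y)\subset N^1(X/Y)$. It is the interior of the union of the translates of the movable cone under a reflection group. We also define a set of \textit{roots} $V(X/Y)\subset N_1(X/Y)$, using Du Val hyperplane sections of contractions of minimal models. Put
\begin{align*}
H_v&=\{\beta+i\omega\mid(\beta+i\omega)\cdot v\in\ZZ\},\\
\Omega&=\{\beta+i\omega\mid\omega\in\tT(X/Y)\}\setminus\bigcup_{v\in V(X/Y)}H_v.
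\end{align*}

\begin{thm}\label{main2}
The map $\zZ\colon\Stabn^{\circ}(X/Y)\to\Omega$ is a regular covering.

If $X$ is a projective Calabi-Yau 3-fold, then $\tT(X/Y)$ is the interior of the movable cone. In this case the whole of $\Stabn(X/Y)$ is a covering of $\Omega$, and $\Omega$ is its quotient by the group of autoequivalences of $\dD_{X/Y}$ acting trivially on $\Lambda$.
\end{thm}

The Galois group is given in Theorem~\ref{gal}. For a small resolution, the first assertion of Theorem~\ref{main2} is the theorem of~\cite{T1} and~\cite{HW}.

To prove Theorem~\ref{main1} we recover $W$ from the stable objects of class $\delta$. Ouchi~\cite{Ou} follows this plan for K3 surfaces, using general results on proper moduli spaces. These do not apply here. The category $\dD_{X/Y}$ need not have a generator, and stability is not known to be open in families whose supports move. We therefore use families over curves only, and compare the stable objects with a minimal model through a negativity lemma. The borrowed techniques are the intersection theorem argument of~\cite{BKR}, the families of t-structures of~\cite{AP}, the positivity lemma of~\cite{BM2}, and the tilting theory of~\cite{V1,V2,IW,HW}.

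The examples in Section 5 show that in general $\Stab(X/Y)$ is disconnected and the covering is not universal. We do not determine the full group of autoequivalences. For projective $X$ we do not claim that the equivalences in Theorem~\ref{main1} extend to $D^b(X)$.

\section{Generalities}

Points are closed points. A \textit{curve in $X_0$} is a closed subset of dimension at most one, and \textit{almost all} means all but finitely many. We write $p_X$ for a projection onto $X$, and $\hH^i$ for cohomology sheaves. Everything of finite type over $Y$ descends to an \'etale neighbourhood of $0$ in a variety, and we pass to such a neighbourhood when quoting results on varieties. We use the cone theorem, the base point free theorem, the negativity lemma, and the existence and termination of flops; see~\cite{KM}, and~\cite{LM} for an excellent base. Serre duality on $\dD_{X/Y}$ reads $\Ext^i(E,F)\cong\Ext^{3-i}(F,E)^*$.

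\subsection{Stability conditions}

A stability condition $\sigma=(Z,\pP)$ has the \textit{support property} with constant $K$ if $\|\cl(E)\|\le K|Z(E)|$ for all semistable $E$. We need the following standard facts.

\begin{itemize}
\item[(S1)] (\cite{Br1,Ba}) The space $\Stab(X/Y)$ is Hausdorff, and the central charge map is a local homeomorphism. It has a section through $\sigma$ over a ball whose radius depends only on $K$. The constant $K$ can be chosen locally uniformly, and semistability of a given object is a closed condition.

\item[(S2)] (\cite[Section 9]{Br2}, \cite[Section 3]{BM1}) Each $\sigma\in\Stabn(X/Y)$ is the centre of a ball in which the following holds. An object $E$ of class $\delta$ is stable of phase one at the point over $\beta'+i\omega'$ if and only if $E\in\pP(1)$ and $\omega'\cdot[A]>0$ for all $0\neq A\subsetneq E$ in $\pP(1)$. For semistability replace $>$ by $\ge$. Only finitely many classes $[A]$ occur.

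\item[(S3)] (\cite[Proposition 5.0.1]{AP}) If $Z$ takes values in $\mathbb{Q}+i\mathbb{Q}$, then $\pP((0,1])$ is noetherian.
\end{itemize}

The classes $[A]$ in (S2) are non-zero, since $-1<Z(A)<0$. The hyperplanes $\omega'\cdot[A]=0$ pass through $\sigma$ and divide the ball into finitely many open \textit{cells}. We call $\sigma$ \textit{generic} if all semistable objects of class $\delta$ are stable. Points of cells are generic. Near a generic point, the set of stable objects of class $\delta$ is constant.

\subsection{Two facts on sheaves}

The first is a form of the acyclicity lemma of Peskine and Szpiro~\cite{PS}.

\begin{lem}\label{acyc}
Let $E$ be a complex of vector bundles in degrees $[-k,0]$ on a regular scheme, with support of codimension at least $c$. Then $\hH^i(E)=0$ for $i<c-k$. If $c=k$, then $E$ is zero or a sheaf of pure codimension $c$.
\end{lem}

In particular, $E\in\dD_{X/Y}$ is a sheaf if $\Ext^i(E,\oO_x)=0$ for all $x$ and all $i\notin[0,2]$.

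For $\beta\in N^1(X/Y)$ put $\theta_\beta(E)=\chi(E)-\beta\cdot[E]$. A non-zero sheaf $F$ is \textit{$\beta$-null} if $\theta_\beta(F)=0$ and $\theta_\beta(F')\le0$ for all subsheaves $F'$. It is then $\sigma_{(\beta,\omega)}$-semistable for every ample $\omega$. If $\beta$ is rational, we can twist by a line bundle to make $\beta$ ample, and the condition becomes Simpson semistability. Langton's theorem~\cite[Theorem 2.B.1]{HL} therefore gives the second fact: \textit{for rational $\beta$, a $\beta$-null sheaf on the generic fibre of a projective scheme over a discrete valuation ring has a $\beta$-null flat limit.}

\section{Geometry of Calabi-Yau fibre spaces}

The lemmas of this section are proved in Section 7.

\subsection{Minimal models and thin contractions}

A minimal model $W$ is obtained from $X$ by flops~\cite{Ko}. So $W$ and $X$ agree outside curves in their closed fibres, and we identify $N^1(W/Y)$ with $N^1(X/Y)$. The ample cones $A(W/Y)$ are pairwise disjoint. By~\cite[Theorem 2.3]{Ka}, the closed movable cone and the big cone satisfy
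$$\Mov\cap\Bigc=\bigcup_W\overline{A}(W/Y)\cap\Bigc.$$

\begin{defi}
A thin contraction is a birational morphism $g\colon W\to\overline{W}$ onto a normal projective $Y$-scheme, whose exceptional locus meets $W_0$ in dimension at most one. It is extremal if the contracted curves span one ray. A class $\omega$ is thin on $W$ if it is the pull-back of an ample class by a thin contraction, which we denote by $g_\omega$.
\end{defi}

The identity is a thin contraction. The fibres of a thin contraction have dimension at most one. It may contract a divisor $E$, in which case $f(E)$ is one dimensional.

\subsection{Roots}

Let $g$ be thin, and let $p\in\overline{W}$ be a point with a one dimensional fibre. Write $W_p\to\Spec R_p$ for the base change of $g$ to the henselization at $p$. No crepant divisor lies over $p$, so $R_p$ is a compound Du Val singularity~\cite[Section 5.3]{KM}. The preimage $S\subset W_p$ of a general hyperplane section is a crepant partial resolution of a Du Val singularity~\cite[Theorem 1.14]{Re}. Let $\pi\colon\widetilde{S}\to S$ be the minimal resolution.

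Let $V(g)\subset N_1(X/Y)$ be the set of non-zero classes $\pi_*\alpha$, where $p$ varies and $\alpha$ is a cycle of complete curves on $\widetilde{S}$ with $\alpha^2=-2$. This set is finite, and each element is effective up to sign.

\begin{lem}\label{root}
(i) If $F$ is a one dimensional sheaf supported on a fibre of $g$ and $\End(F)=\CC$, then $[F]\in V(g)$.

(ii) If $v\in V(g)$ is effective, $\beta$ is rational and $\beta\cdot v\in\ZZ$, then there is a $\beta$-null sheaf $F$ with $[F]=v$.
\end{lem}

We call $\beta$ \textit{regular} for $g$ if $\beta\cdot v\notin\ZZ$ for all $v\in V(g)$. The connected components of the set of regular classes are the \textit{alcoves}. There are finitely many of them modulo $\Pic(W)$.

\subsection{Standard equivalences}

Consider the sheaves in $\dD_{W/Y}$ which are supported on finitely many fibres of $g$. They have a torsion pair, whose torsion part consists of the sheaves with $\theta_\beta>0$ on every non-zero quotient. Let $\bB_\beta$ be the tilted heart, placed in degrees $-1$ and $0$. For any ample $H$, it is generated under extensions by the $\sigma_{(\beta,H)}$-stable sheaves $F$ on fibres with $\theta_\beta(F)>0$, and by the shifts $F[1]$ of those with $\theta_\beta(F)\le0$.

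\begin{lem}\label{tilt}
Let $\beta$ be regular. There is a tilting bundle $\vV$ on $W_p$, depending only on the alcove of $\beta$, such that $\dR\Hom(\vV,-)$ identifies the objects of $\bB_\beta$ supported over $p$ with the $\End(\vV)$-modules of finite length. The function $\theta_\beta$ is positive on the non-zero ones.
\end{lem}

\begin{prop}\label{std}
Let $g\colon W\to\overline{W}$ be thin, and fix an alcove. There are a minimal model $W^+$, a thin contraction $g^+\colon W^+\to\overline{W}$, an equivalence $\Phi\colon D^b(W^+)\to D^b(W)$, and an automorphism $\lambda$ of the lattice in $N^1(X/Y)$, with the following properties.

(i) The kernel of $\Phi$ is supported on $W^+\times_{\overline{W}}W$, and it is $\oO_\Delta$ over the locus where $g$ is an isomorphism.

(ii) $\Phi(\oO_w)\in\bB_\beta$ for all $w\in W_0^+$ and all $\beta$ in the alcove.

(iii) For $E\in\dD_{W^+/Y}$ we have $\chi(\Phi E)=\chi(E)$ and $D\cdot[\Phi E]=\lambda(D)\cdot[E]$.

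(iv) $\lambda$ fixes $g^*N^1(\overline{W}/Y)$, and $\lambda(D)-D$ is a combination of $g$-exceptional divisors. For some ample $H$ on $W$, the class $\lambda(-H)$ is $g^+$-ample.
\end{prop}

\Proof
We first work over $R_p$. The algebra $\End(\vV)$ is a non-commutative crepant resolution of $R_p$. Consider its modules with the dimension vector of $\oO_x$. A proper non-zero submodule $A$ has $0<\theta_\beta(A)<1$, so $[A]\neq0$. Hence $H\cdot[A]\neq0$ for all such $A$ if $H$ is a general ample divisor.

The modules with $H\cdot[A]<0$ for all such $A$ have a fine moduli space, projective over $R_p$, by~\cite{Ki}. By~\cite[Theorem 6.3.1]{V2}, its main component $W_p^+$ is a crepant resolution of $\Spec R_p$, and the universal family gives a derived equivalence. Regard this family as a complex $\eE$ on $W_p^+\times W_p$. For a line bundle $L$ put
\begin{equation}\label{lambda}
\lambda(L)=\det\dR p_{W_p^+*}(\eE\otimes L),
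\end{equation}
and normalize $\eE$ so that $\lambda(\oO)$ is trivial. Then $\lambda(-H)$ is the polarization given by geometric invariant theory.

The image $\Sigma\subset\overline{W}$ of the exceptional locus is finite over $Y$. It is therefore a disjoint union of local schemes, one inside each $\Spec R_p$. Away from $\Sigma$ the moduli space is the base and $\eE=\oO_\Delta$. The kernels have no negative self-extensions, so the local data glue with the identity over $\overline{W}\setminus\Sigma$ by \'etale descent. The resulting algebraic space $W^+$ is projective over $\overline{W}$, since $\lambda(-H)$ is relatively ample. So it is a minimal model. The morphisms $g$ and $g^+$ have the same exceptional divisors, so $g^+$ is thin. This gives (i) and (ii).

The complex in (\ref{lambda}) has rank one. Hence
\begin{equation}\label{RR}
\chi(\Phi E\otimes L)=\chi(E)+\lambda(L)\cdot[E].
\end{equation}
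This proves (iii), and shows that $\lambda$ induces a linear map on numerical classes. The same formula for $\Phi^{-1}$ gives an integral inverse. Finally (i) shows that $\lambda(L)=L$ away from $\Sigma$, and that the cycles of $E$ and $\Phi E$ differ only in contracted curves. This proves (iv).
\Endproof

If $g$ is extremal, we call $\Phi$ a \textit{standard equivalence}. If moreover $g$ is small, then $\lambda=1$ and $W^+$ is the flop of $W$.

Suppose that $g$ is extremal and contracts a divisor $E$. We call such a divisor \textit{reflective}. Let $F_E$ be the linear form on $N^1(X/Y)$ given by the degree on the generic fibre of $E\to f(E)$, scaled by a positive number so that $F_E(E)=-2$. It does not depend on the minimal model, and its kernel is $g^*N^1(\overline{W}/Y)$. By (iv) we have $\lambda(D)=D+cF_E(D)E$, and $\det\lambda=\pm1$ gives $c\in\{0,1\}$. If $c=0$ then $-H$ is $g^+$-ample, which contradicts $F_E(H)>0$. So $\lambda$ is the reflection
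$$s_E(D)=D+F_E(D)E.$$

\subsection{The reflected movable cone}

\begin{defi}
Let $\gG$ be the group generated by the reflections $s_E$, for the reflective divisors of all minimal models. We put
$$\cC=\bigcup_{\phi\in\gG}\phi(\Mov\cap\Bigc),\qquad V(X/Y)=\bigcup_{\phi\in\gG}\bigcup_g\phi V(g),$$
where $g$ runs over the thin contractions of all minimal models, and $\gG$ acts on $N_1(X/Y)$ by duality. The cone $\tT(X/Y)$ is the interior of $\cC$.
\end{defi}

If $Y$ is a point there are no reflective divisors, so $\tT(X/Y)$ is the interior of $\Mov$.

\begin{lem}\label{cone}
(i) If $\phi A(W/Y)$ meets $\phi'A(W'/Y)$ for $\phi,\phi'\in\gG$, then $\phi=\phi'$ and $W=W'$.

(ii) The cone $\cC$ is convex.

(iii) Every class in $\tT(X/Y)$ has the form $\phi(\omega)$, with $\phi\in\gG$ and $\omega$ thin on a minimal model.
\end{lem}

\begin{defi}
$\FM(X)\subset\Eq(X)$ is the set of pairs $(W,\Phi)$ in which $\Phi$ is a composition of standard equivalences and their inverses.
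\end{defi}

By Proposition~\ref{std} (iii), such a pair satisfies $\zZ\circ\Phi_*=\phi\circ\zZ$ for some $\phi\in\gG$, its \textit{linear part}. Every flop and every $s_E$ comes from a standard equivalence, so every pair $(W,\phi)$ occurs.

\section{The chamber structure on the distinguished component}

\subsection{The large volume region}

\begin{lem}\label{geom}
Let $\sigma\in\Stabn(X/Y)$ lie over $\beta+i\omega$, and let $H$ be ample.

(i) $\sigma\in U_X$ if and only if all $\oO_x$ are stable of phase one. In particular $U_X$ is open.

(ii) $\sigma\in\overline{U}_X$ if and only if all $\oO_x$ lie in $\pP(1)$. In this case $\sigma=\lim_{t\to+0}\sigma_{(\beta,\omega+tH)}$.
\end{lem}

\Proof
In both parts the condition on $\oO_x$ is clearly necessary.

(i) Let $E$ be stable with phase in $(0,1]$, and not a point sheaf. By stability and Serre duality, $\Ext^i(E,\oO_x)=0$ for $i\notin[0,2]$. So $E$ is a sheaf. Thus $\pP((0,1])$ is contained in the standard heart, and hence equals it. It follows that $\omega$ is nef. The hypothesis is open by (S2), so $\omega$ is ample.

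(ii) By Lemma~\ref{acyc}, objects of $\pP(1)$ have cohomology sheaves in degrees $-1$ and $0$ only. Let $0\ne A\subsetneq\oO_x$ in $\pP(1)$. The long exact sequence shows that $A$ is a sheaf. Since $[A]\neq0$, we get $(\omega+tH)\cdot[A]>0$. By (S2) and (i), the deformation of $\sigma$ over $\beta+i(\omega+tH)$ lies in $U_X$ for small $t>0$.
\Endproof

Suppose that two chambers $U(W,\Phi)$ and $U(W',\Phi')$ meet. Then $\Phi^{-1}\Phi'$ identifies the standard hearts, and hence their simple objects, the point sheaves. By Lemma~\ref{geom} (i) the two chambers are equal.

\subsection{The boundary of $U_X$}

\begin{prop}\label{bdry}
Let $W$ be a minimal model.

(i) $\zZ(\overline{U}_W)\cap H_v=\emptyset$ for every thin contraction $g$ of $W$ and every $v\in V(g)$.

(ii) A point $\beta+i\omega$ lies in $\zZ(\overline{U}_W)$ if and only if $\omega$ is thin on $W$ and $\beta$ is regular for $g_\omega$.

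(iii) In that case the point of $\overline{U}_W$ over $\beta+i\omega$ lies in $\Phi_*\overline{U}_{W^+}$, where $\Phi$ is given by Proposition~\ref{std} for $g_\omega$ and the alcove of $\beta$.
\end{prop}

\Proof
Fix an ample divisor $H$ on $W$.

\Step{1}{Assertion (i) holds.}

Suppose that $\sigma\in\overline{U}_W$ lies over $\beta+i\omega\in H_v$, with $v$ effective. By (S2) and Lemma~\ref{geom} (ii), a small change of $\beta$ keeps $\sigma$ in $\overline{U}_W$. So we may assume that $\beta$ is rational. The sheaf of Lemma~\ref{root} (ii) is semistable for all $\sigma_{(\beta,\omega+tH)}$, and hence for $\sigma$. But its central charge is zero, a contradiction.

\Step{2}{If $\sigma\in\overline{U}_W$ lies over $\beta+i\omega$, then $\omega$ is thin.}

The class $\omega$ is nef. Choose $K$ such that $|H\cdot[E]|\le K|Z(E)|$ for semistable objects $E$, throughout a neighbourhood of $\sigma$. An integral curve $\Gamma\subset W_0$ carries a line bundle with $|\theta_\beta|\le1$. It is stable on $U_W$, so it is $\sigma$-semistable. Thus
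$$H\cdot\Gamma\le K(\omega\cdot\Gamma+1).$$
Apply this to complete intersections of high degree in a subvariety $S\subset W_0$ of dimension $k\ge2$. We obtain
$$H\cdot D_1\cdots D_{k-1}\cdot S\le K\,\omega\cdot D_1\cdots D_{k-1}\cdot S$$
for ample $D_j$, and by continuity for nef $D_j$. Therefore $\omega^k\cdot S\ge K^{-k}H^k\cdot S>0$.

This shows that $\omega$ is big if $\dim Y\le1$. If $\dim Y=3$ every class is big. Let $\dim Y=2$, and let $F$ be the class of a general fibre. For rational $\beta'$ there is a semistable bundle with $\theta_{\beta'}=0$ on the genus one curve over a general arc through $0$, after a base change. It has a $\beta'$-null limit on $W_0$, whose class is a multiple of $F$. Take $t>0$ small and then $\beta'$ close to $\beta$. The support property at $\sigma_{(\beta',\omega+tH)}$ gives $H\cdot F\le K(\omega+tH)\cdot F$. So $\omega\cdot F>0$, and $\omega$ is big.

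By the base point free theorem, $\omega$ is the pull-back of an ample class by a birational morphism. No surface $S\subset W_0$ is contracted, since $\omega^2\cdot S>0$. So the morphism is thin.

\Step{3}{Let $\omega$ be thin and $\beta$ regular for $g=g_\omega$. Then $\sigma_t=\sigma_{(\beta,\omega+tH)}$ converges as $t\to+0$, and the limit satisfies (iii).}

By (S1), convergence follows from a bound $H\cdot[E]\le K|Z_t(E)|$ for one dimensional $\sigma_t$-stable sheaves $E$, with $K$ independent of $t$. Suppose first that $E$ lies on a fibre of $g$. Then $[E]$ belongs to the finite set $V(g)$, and $|Z_t(E)|\ge|\theta_\beta(E)|$ is bounded below because $\beta$ is regular.

Suppose now that $E$ does not lie on a fibre, and let $\varphi\in(0,1)$ be its phase. Choose $\mu\in\RR$ so that $\beta_1=\beta+\mu(\omega+tH)$ satisfies $\theta_{\beta_1}(E)=0$. The objects of $\bB_{\beta_1}$ lie in $\pP_t((\varphi,\varphi+1])$, and no shift of $E$ is among their stable factors. Hence
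\begin{equation}\label{van}
\Ext^i(E,A)=0\qquad\text{for }A\in\bB_{\beta_1},\ i\notin[0,2].
\end{equation}
By Lemma~\ref{root} (i), the positive values of $\theta_{\beta_1}$ on stable sheaves on fibres are bounded away from zero. So for small $\eta>0$ the class $\beta_2=\beta_1+\eta H$ is regular, and $\bB_{\beta_2}=\bB_{\beta_1}$.

Let $\Phi'$, $\lambda'$ and $H'$ be given by Proposition~\ref{std} for the alcove of $\beta_2$. By (\ref{van}) and Lemma~\ref{acyc}, $\Phi'^{-1}(E)$ is a sheaf. The class $\lambda'(\omega-\varepsilon H')$ is ample for some $\varepsilon>0$. It follows that
$$\varepsilon H'\cdot[E]\le\omega\cdot[E]\le|Z_t(E)|.$$
Twisting $E$ and $\beta_2$ by a line bundle preserves (\ref{van}) and $[E]$. So finitely many alcoves, and hence finitely many pairs $(\varepsilon,H')$, suffice for all $E$ and $t$. This gives the bound.

Let $\sigma_0$ be the limit. The stable sheaves on fibres do not depend on $t$. Their phases tend to $1$ if $\theta_\beta>0$, and to $0$ if $\theta_\beta<0$. Thus $\bB_\beta\subset\pP_0(1)$. Now (iii) follows from Proposition~\ref{std} (ii) and Lemma~\ref{geom} (ii).
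\Endproof

\subsection{Chambers in $\Stabn^{\circ}(X/Y)$}

\begin{prop}\label{cham}
We have
$$\Stabn^{\circ}(X/Y)=\bigcup_{(W,\Phi)\in\FM(X)}\overline{U}(W,\Phi).$$
The closed chambers containing a given point cover a neighbourhood of it. Moreover $\CC\cdot\Stabn^{\circ}(X/Y)$ is a connected component of $\Stab(X/Y)$.
\end{prop}

\Proof
All these chambers lie in $\Stabn^{\circ}(X/Y)$, by Proposition~\ref{bdry} (iii). Let $\sigma$ be in the closure of their union, and consider the cells at $\sigma$. By Lemma~\ref{geom} (i), a chamber which meets a cell contains it. So some cell lies in a chamber $U(W,\Phi)$.

Take a general point of the wall between this cell and an adjacent one. If the point is in $U(W,\Phi)$, so is the adjacent cell. Otherwise it lies over the interior of a facet of the nef cone of $W$. By Proposition~\ref{bdry} (ii) this facet defines an extremal thin contraction. By Proposition~\ref{bdry} (iii), composing $\Phi$ with a standard equivalence gives a second chamber with this point in its closure. It differs from $U(W,\Phi)$ by Lemma~\ref{cone} (i), so it contains the adjacent cell.

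Thus all cells at $\sigma$ lie in chambers. The union of the closed chambers is therefore open and closed, and the first two assertions follow.

The set $\CC\cdot\Stabn^{\circ}(X/Y)$ is a component of the open set $\{Z(\delta)\neq0\}$. Each of its points has a semistable object of class $\delta$. As $K$ is locally uniform, $Z(\delta)\neq0$ on its closure. So it is closed.
\Endproof

\section{Stability conditions and covering spaces}

Let $G^{\circ}$ be the group of those $\Phi$ for which $(X,\Phi)\in\FM(X)$ has trivial linear part.

\begin{thm}\label{gal}
The map $\zZ\colon\Stabn^{\circ}(X/Y)\to\Omega$ is a regular covering. Its Galois group is the quotient of $G^{\circ}$ by the subgroup of elements given by tensoring with line bundles.
\end{thm}

\Proof
Let $\Omega'$ be the image of $\Stabn^{\circ}(X/Y)$. It is open.

\Step{1}{The map $\zZ$ is a regular covering of $\Omega'$, with the stated group.}

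Let $\sigma$ and $\sigma'$ have the same image. Take sections $s,s'$ through them over a small ball. By Proposition~\ref{cham} there is a point $z$ with $s(z)\in U(W,\Phi)$ and $s'(z)\in U(W',\Phi')$. By Lemma~\ref{cone} (i) we have $W=W'$ and $\Phi'\Phi^{-1}\in G^{\circ}$. This element takes $s(z)$ to $s'(z)$. So it takes $s$ to $s'$, and $\sigma$ to $\sigma'$.

Thus $G^{\circ}$ is transitive on the fibres. The translates of a local section are equal or disjoint, so $\zZ$ is a regular covering. An element of $G^{\circ}$ acts trivially if and only if it preserves $U_X$, that is, takes point sheaves to point sheaves. Its kernel is then a line bundle on the graph of an automorphism. This automorphism is the identity by Proposition~\ref{std} (i).

\Step{2}{We have $\Omega\subset\Omega'$, and the imaginary parts of points of $\Omega'$ form $\tT(X/Y)$.}

By Propositions~\ref{bdry} and~\ref{cham}, these imaginary parts are the translates of the thin classes under $\gG$. They form an open subset of $\cC$, which equals $\tT(X/Y)$ by Lemma~\ref{cone} (iii). The inclusion follows from Proposition~\ref{bdry} (ii).

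\Step{3}{The set $\Omega'$ does not meet $H_v$ for $v\in V(X/Y)$.}

Fix $n\in\ZZ$, and put
$$h=\{\beta\mid\beta\cdot v=n\},\qquad J=\{\omega\in\tT(X/Y)\cap v^{\perp}\mid(h+i\omega)\cap\Omega'=\emptyset\}.$$
We use the following consequence of path lifting. If $(W,\Phi)\in\FM(X)$ has linear part $\phi$, then every point of $\Omega'$ with imaginary part in $\phi\overline{A}(W/Y)$ lies in $\zZ(\overline{U}(W,\Phi))$. Together with Proposition~\ref{bdry} (i), this shows that $J$ is non-empty. It is closed in $\tT(X/Y)\cap v^\perp$, since $\Omega'$ is open.

Let $\omega\in J$, and let $\omega'\in v^{\perp}$ be close to $\omega$. By Proposition~\ref{cham}, both lie in one cone $\phi\overline{A}(W/Y)$. We may assume $\phi=1$. No $\beta\in h$ is regular for $g_\omega$. Hence $h=\{\beta\mid\beta\cdot u=m\}$ for some $u\in V(g_\omega)$ and $m\in\ZZ$. Then $u$ is proportional to $v$, so $h+i\omega'\subset H_u$. By path lifting and Proposition~\ref{bdry} (i) again, $\omega'\in J$.

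So $J$ is also open. Since $\tT(X/Y)\cap v^{\perp}$ is convex, it equals $J$.
\Endproof

\begin{rmk}\emph{
For a small resolution we have $\tT(X/Y)=N^1(X/Y)$. Taking $\omega=0$ in Step 3 shows that all the hyperplanes come from $V(f)$. If the surface $S$ is smooth, $V(f)$ is the root system of~\cite{T1}.}
\end{rmk}

\subsection*{Examples}

Let $X$ be a general quintic 3-fold. It has no thin contraction besides the identity, so $\Stabn^{\circ}(X/Y)=U_X$ is the upper half plane. By Theorem~\ref{main1}, every component of $\Stabn(X/Y)$ is a copy of it. As in~\cite{No}, the spherical twist in a line produces a new component of $\Stab(X/Y)$, because it takes the points of the line to complexes which are not shifted sheaves.

Next let $X\subset\mathbb{P}^4\times\mathbb{P}^4$ be the intersection of five general divisors of bidegree $(1,1)$. Its Picard number is two, and both projections are flopping contractions of lines. Their exceptional loci $C_1$ and $C_2$ are disjoint. Indeed, the pairs of meeting lines of bidegrees $(1,0)$ and $(0,1)$ form a family of dimension $14$, and each pair imposes $15$ conditions on $X$.

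By van Kampen's theorem, $\pi_1(\Omega)$ is the fundamental group of a graph, with a vertex for each minimal model and an edge for each alcove on each wall. Let $a_j$ be a loop which leaves the ample cone through one alcove on the wall of $C_j$ and returns through another. Then $a_1$ and $a_2$ do not commute. The corresponding $\Phi_j\in G^{\circ}$ fixes the objects supported away from $C_j$, and preserves the category of objects supported on $C_j$. So the commutator of $\Phi_1$ and $\Phi_2$ fixes every $\oO_x$, and acts trivially. Hence $\Stabn^{\circ}(X/Y)$ is not simply connected.

\section{The other components}

The main theorems will follow from the next proposition.

\begin{prop}\label{key}
Let $\tau\in\Stabn(X/Y)$ be generic, with $\zZ(\tau)=\beta+i\omega$ rational. Then $\tau\in U(W,\Phi)$ for some $(W,\Phi)\in\Eq(X)$. If $Y$ is a point, $\Phi$ can be chosen to induce the identity on $\Lambda$.
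\end{prop}

We fix $\tau=(Z,\pP)$, and stability refers to $\tau$. The heart $\aA=\pP((0,1])$ is noetherian, and we write $H^i$ for its cohomology functors. If an object of class $\delta$ lies in a shift of $\aA$, then the shift is even and the object is stable. To form moduli spaces we spread $f$ out to a morphism from a smooth variety to an affine variety, on which the line bundles spanning $N^1(X/Y)$ are defined. We keep the notation $X\to Y$. Lemmas~\ref{fam}, \ref{gkr}, \ref{mod} and~\ref{nonempty} are proved in Section 7.

\subsection{Families over curves}

Let $T$ be a smooth connected curve. A \textit{bounded family} over $T$ is an object $\fF\in D^b(X\times T)$ supported on $C\times T$, for some curve $C\subset X_0$.

\begin{lem}\label{fam}
Let $\fF$ be a bounded family over $T$.

(i) There is a curve in $X_0$ which supports every $H^i(\fF_t)$ for almost all $t$.

(ii) If $\fF_t\in\aA$ for one $t$, then this holds for almost all $t$. Moreover, over each affine open subset of $T$ there is a bounded family with all fibres in $\aA$ which is generically isomorphic to $\fF$.

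(iii) If $T$ is projective and all $\fF_t$ lie in $\aA$, then $\omega\cdot[\dR p_{X*}\fF]\ge0$.
\end{lem}

The next lemma is related to results of~\cite{GKR} on curves. It holds over any algebraically closed extension of $\CC$.

\begin{lem}\label{gkr}
Let $A\to\oO_x\to B$ be a triangle on $X$, where $A$ and $B$ are non-zero and have proper supports of dimension at most one. If $\Ext^i(A,B)=0$ for all $i\le0$, then $\Supp A$ contains a rational curve through $x$.
\end{lem}

Call $x\in X_0$ \textit{good} if $\oO_x$ is stable, and \textit{bad} otherwise. By Lemma~\ref{fam} (ii), an irreducible curve with one good point has only finitely many bad points. If $x$ is bad, Lemma~\ref{gkr} applies to a truncation triangle of $\oO_x$. Combining this with Lemma~\ref{fam} (i), we see that \textit{almost all points of a non-rational irreducible curve are good}. In particular, good points are dense in every subvariety of $X_0$ of dimension at least two.

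\subsection{Limits of points}

Consider the complexes $E$ on $X$ with proper support of dimension at most one, which satisfy $\chi(E)=1$, $\End(E)=\CC$ and $\Ext^{<0}(E,E)=0$. By~\cite{Li}, applied to a smooth compactification $\overline{X}$, they are parametrized by an algebraic space locally of finite type. It contains $X$ as an open subspace. Let $M$ be the closure of $X$, with the reduced structure. It need not be separated.

Since $\chi=1$, there is a universal family $\eE$ on $M\times X$. We write $E_w$ for its fibres. We define line bundles $\lambda(L)$ on $M$ as in (\ref{lambda}), and normalize $\eE$ so that $\lambda(\oO)$ is trivial. Then $\lambda(L)|_X=L$. Functions on $Y$ act on each $E_w$ by scalars, which gives a morphism $M\to Y$. Let $M_0$ be the fibre over $0$. Let $\qQ$ be the perfect complex on $M\times M$ with fibres $\dR\Hom(E_v,E_w)$.

\begin{lem}\label{mod}
(i) If $\Ext^*(E_v,E_w)$ is concentrated in two consecutive degrees, then it is zero.

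(ii) The diagonal $\Delta$ is closed in an open subspace of $M\times M$, on which $\qQ$ is locally isomorphic to $\oO_\Delta[-3]$.

(iii) $M$ is smooth, it is a connected component of the moduli space, and it has a nowhere vanishing three-form.
\end{lem}

Let $\sS$ be the set of points $w\in M_0$ for which $E_w$ is stable.

\begin{lem}\label{nonempty}
The set $\sS$ is non-empty.
\end{lem}

No $E_v$ is a non-trivial shift of an $E_w$. Otherwise that shift would preserve the component $M$, and $X$ and its shift would be disjoint dense open subsets. So stability and Lemma~\ref{mod} (i) give
\begin{equation}\label{orth}
\Ext^*(E_v,E_w)=0\qquad\text{for }v\neq w\text{ in }\sS.
\end{equation}
In particular $\Delta$ is closed near every point of $\sS\times\sS$. Semicontinuity, (\ref{orth}) and Lemma~\ref{mod} (ii) also give the following uniqueness statement.

\begin{itemize}
\item[(U)] Let $u,u'\colon T\to M$ send a point $0\in T$ into $\sS$. If $\Ext^*(E_{u(t)},E_{u'(t)})\neq0$ for almost all $t$, then $u=u'$ near $0$.
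\end{itemize}

An \textit{$\sS$-curve} is a morphism from a smooth projective curve to $M_0$ with all values in $\sS$, or the image of such a morphism. Suppose that $u\colon T\to M_0$ has one value in $\sS$ and that $u^*\eE$ is bounded. By Lemma~\ref{fam} (ii), almost all values of $u$ lie in $\sS$. By the same lemma and (U), $u$ agrees generically with a unique $\sS$-curve defined on the completion of $T$. We call it the \textit{stable model} of $u$. The phase is constant along it.

It follows that if a curve $B\subset X_0$ has no good points, then its closure in $M$ does not meet $\sS$.

\begin{lem}\label{nbhd}
For $w\in\sS$ there are a quasi-compact open neighbourhood $M'\subset M$ of $w$, and a curve $B\subset X_0$ without good points, with the following properties. The set $M_0'\setminus X$ has dimension at most one, lies in $\sS$, and parametrizes objects supported on $B$. Moreover $M'\cap B=\emptyset$.
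\end{lem}

\Proof
Consider the support of $\eE$ in $(M_0\setminus X)\times X_0$. Let $\Sigma$ be an irreducible component which meets $\{w\}\times X_0$, and let $B_\Sigma$ be the closure of its image in $X_0$.

Suppose that $B_\Sigma$ has a good point. Then good points are dense in $B_\Sigma$. So there is a smooth curve $(u,\nu)\colon T\to\Sigma$ such that $u(0)=w$ and $\nu$ has a good value. Let $u'$ be the stable model of $\nu$. For almost all $t$ we have $u'(t)=\nu(t)\in\Supp E_{u(t)}$. By (U), $u=u'$ near $0$. This is absurd, since $u$ does not meet $X$.

So $B_\Sigma$ has no good points, and $\dim B_\Sigma\le1$. Let $B$ be the union of these curves. As $X_0$ is proper, the objects of $M_0'\setminus X$ are supported on $B$ if $M'$ is small enough.

The support of $\eE$ contains the closure of the diagonal of $X$. Hence a divisor of $M'$ contained in $M_0'\setminus X$ would have its centre on $X$ inside $B$. It would have positive discrepancy, so the three-form of Lemma~\ref{mod} (iii) would vanish along it. Therefore $\dim(M'_0\setminus X)\le1$. Almost all points of each component through $w$ lie in $\sS$. We remove the remaining points, the other components, and the closure of $B$.
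\Endproof

Consequently $u^*\eE$ is bounded for every $u\colon T\to M_0$ with a value in $\sS$. For an $\sS$-curve $u$, Riemann-Roch on $T$ gives $\deg u^*\lambda(L)=L\cdot[\dR p_{X*}u^*\eE]$. We extend $\lambda$ linearly, and apply Lemma~\ref{fam} (iii) to the rational stability conditions near $\tau$. They have the same set $\sS$. We obtain
\begin{equation}\label{pos}
\deg u^*\lambda(\omega')\ge0\quad\text{for all $\sS$-curves $u$ and all $\omega'$ in a neighbourhood of $\omega$.}
\end{equation}

For $G\in\dD_{X/Y}$, let $\Psi(G)$ be the dual of the perfect complex on $M$ with fibres $\dR\Hom(G,E_w)$. It is supported on $M_0$, and it restricts to $G$ on $X$. Put $s(G)=\sS\cap\Supp\Psi(G)$.

\begin{lem}\label{finite}
We have $s(G)=\bigcup_is(H^iG)$, and this set is a finite union of $\sS$-curves and points.
\end{lem}

\Proof
Let $w\in\sS$. After shifting $\eE$ we may assume $E_w\in\aA$. By Lemma~\ref{nbhd}, $\Supp\Psi(G)$ has dimension at most one near $w$. Let $G\in\aA$ be stable. If $G=E_w$, then $\Psi(G)=\oO_w$ near $w$. Otherwise $\Ext^i(G,E_w)=0$ for $i\notin[0,2]$. By Lemma~\ref{acyc}, $\Psi(G)$ is then zero or a pure one dimensional sheaf near $w$, and it is non-zero at $w$ only if $\Hom(G,E_w)\neq0$.

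Thus $G\mapsto\Psi(G)_w$ is t-exact. This proves the first assertion. It also shows that $s$ takes extensions in $\aA$ to unions, and that $s(G)$ is finite for $G\in\pP(1)$.

By induction on $\omega\cdot[G]$, we reduce to the case where $G\in\aA$ has no non-zero subobject in $\pP(1)$, and all its proper quotients lie in $\pP(1)$. Then $G$ is stable of phase less than one. If $s(G)$ is non-empty, it contains a non-constant $\sS$-curve $u\colon T\to M_0$, whose phase we may take to be one. We have $\Hom(G,E_{u(t)})\neq0$ for all $t$. So for a sufficiently ample $L$ on $T$ there is a morphism
$$G\longrightarrow G'=\dR p_{X*}(u^*\eE\otimes L)$$
whose composition with $G'\to E_{u(t)}$ is non-zero for almost all $t$. The image of $G$ in $H^0(G')$ maps onto infinitely many $E_{u(t)}$. So it is not in $\pP(1)$, and it equals $G$. Hence $s(G)\subset s(G')$. Finally $s(G')\subset u(T)$ by (\ref{orth}).
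\Endproof

\subsection{Construction of the equivalence}

\begin{prop}\label{equiv}
Let $W$ be an irreducible regular algebraic space with trivial canonical bundle, proper over the henselian base $Y$. Let $\rho$ be an \'etale $Y$-morphism from an open neighbourhood of $\sS$ in $M$ to $W$, which maps $\sS$ bijectively onto the points of $W_0$. Suppose that over some neighbourhood of each curve $C\subset W_0$ there is a section $e$ of $\rho$ with $e(C)\subset\sS$.

Then the kernels $e^*\eE$ define an equivalence $\Phi\colon\dD_{W/Y}\to\dD_{X/Y}$. The objects $\Phi(\oO_w)$ are stable of a common phase, and
$$\chi(\Phi F)=\chi(F),\qquad L\cdot[\Phi F]=e^*\lambda(L)\cdot[F].$$
\end{prop}

\Proof
The germ of $e$ along $C$ is unique, since $\rho$ is \'etale. So the functors $F\mapsto\dR p_{X*}(e^*\eE\otimes F)$, defined for $F$ supported on $C$, are compatible as $C$ grows. They take values in $\dD_{X/Y}$, because the families over the components of $C$ are bounded. This defines $\Phi$. The phase is constant since $W_0$ is connected, and the formulas follow as in (\ref{RR}).

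Given $G$, choose $C\supset\rho(s(G))$, using Lemma~\ref{finite}. A component of $\Supp e^*\Psi(G)$ which meets $C$ has dimension at most one, and $e$ sends almost all of its points into $\sS$. So it lies in $C$. After shrinking the neighbourhood, $e^*\Psi(G)$ is thus an object of $\dD_{W/Y}$. By the projection formula this defines a left adjoint $\Phi^L$ of $\Phi$. Serre duality gives a right adjoint $\Phi^R$.

By (\ref{orth}) and Lemma~\ref{mod} (ii), we have $\Phi^L\Phi(\oO_w)\cong\oO_w$. The counit at $\oO_w$ is non-zero, so it is an isomorphism. Hence $\Phi$ is bijective on $\Ext^*(\oO_w,F)$. The cone of $F\to\Phi^R\Phi F$ is then orthogonal to all point sheaves, so it is zero. Thus $\Phi$ is fully faithful.

By Serre duality, the image of $\Phi$ is an orthogonal direct summand of $\dD_{X/Y}$. The structure sheaf of an integral curve is indecomposable, so all points of the curve lie in the same summand. As $X_0$ is connected, one summand contains all point sheaves and the other is zero.
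\Endproof

\subsection{Proof of Proposition~\ref{key} when $Y$ is a point}

Here $X_0=X$ and $M_0=M$. The bad points might form infinitely many curves, so we cannot treat $\sS$ as an open subset of $M$.

\Step{1}{Let $L$ be a line bundle with $\deg u^*\lambda(L)\ge0$ for all $\sS$-curves $u$. Let $\nu\colon T\to X$ be a morphism from a smooth projective curve with a good value, and let $u$ be its stable model. Then the generic identification extends to a morphism $u^*\lambda(L)\to\nu^*L$.}

Fix $0\in T$. We may assume that $x=\nu(0)$ is bad. Let $\Gamma\subset M\times X$ be the closure of the diagonal of $X$, and put
$$P=\{w\in\sS\mid(w,x)\in\Gamma\}.$$
This set contains $u(0)$, does not meet $X$, and is closed in $s(\oO_x)$. By Lemma~\ref{finite} it is a finite union of $\sS$-curves and points. Covering it by finitely many neighbourhoods, we find $M'\supset P$ and $B\ni x$ with the properties in Lemma~\ref{nbhd}. Put $\Gamma'=\Gamma\cap(M'\times X)$. The projection $\Gamma'\to X$ is an open immersion over $X\setminus B$, and its fibre over $x$ is $P$. This fibre is separated and is covered by projective curves and points, so it is proper.

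The graph of $\nu$ meets $B\times T$ in a finite set. So a general surface in $X\times T$ containing the graph is smooth at $y=(x,0)$, and meets $B\times T$ in a finite set. Let $S$ be a smooth neighbourhood of $y$ in this surface, which meets $B\times T$ only at $y$, and in which the graph has an equation $h$. In $S\times_X\Gamma'$ take the closure of the part over $S\setminus\{y\}$, and resolve its singularities. We get a smooth two dimensional algebraic space with a morphism $\pi\colon S'\to S$. This morphism is an open immersion over $S\setminus\{y\}$, and $\pi^{-1}(y)$ is proper. The morphism $u$ gives a lift of the germ $(T,0)$ to $S'$.

We work near the connected component of $\pi^{-1}(y)$ which meets this lift. Let $C_1,\dots,C_r$ be its irreducible curves. The generic identification is a rational section of $L\otimes\lambda(L)^{-1}$ on $S'$. Its divisor $N$ is a combination of the $C_j$, and
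$$N\cdot C_j=-\lambda(L)\cdot C_j\le0.$$
It suffices to show that $N\ge0$. Suppose not. The divisor $\mathrm{div}(\pi^*h)$ contains every $C_j$ and has degree zero on each. Choose $c>0$ so that $N'=N+c\,\mathrm{div}(\pi^*h)$ is effective and omits some $C_j$. Since $N'\cdot C_j\le0$, an omitted curve is disjoint from $N'$. By connectedness, all the $C_j$ are disjoint from $N'$. But $N'$ contains the lift of $T$, a contradiction.

\Step{2}{We may assume that $\omega$ is ample.}

By (\ref{pos}) and Step 1, all $\omega'$ near $\omega$ are non-negative on every irreducible curve with a good point. Good points are dense, so every covering family of irreducible curves has such a member. By~\cite{BDPP} all these $\omega'$ are pseudo-effective. Hence $\omega$ is big.

If $\omega$ is not nef, there is an $\omega$-negative extremal contraction. It is not divisorial, since a contracted curve would pass through a good point of the divisor. So it is a flopping contraction. We replace $X$ by the flop, and $\tau$ by its image under a standard equivalence. This does not change $\beta+i\omega$. We repeat the argument, and after finitely many flops $\omega$ is nef. A small rational deformation of $\tau$ then makes $\omega$ ample, and does not change the stable objects of class $\delta$.

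\Step{3}{The identity of $X$ extends to a morphism $\rho$ from a neighbourhood of $\sS$ to $X$. It is Zariski locally an open immersion, and it maps $\sS$ bijectively onto the points of $X$.}

Let $L$ be a very ample multiple of $\omega$. Let $w\in\sS$, and take $M'$ and $B$ as in Lemma~\ref{nbhd}. Since $M'\setminus X$ has codimension at least two, sections of $L$ extend to sections of $\lambda(L)$ on $M'$. Choose a curve through $w$ which meets $X$. It gives $\nu$ and $u$ as in Step 1, with $u(0)=w$. If a section of $L$ does not vanish at $\nu(0)$, then by Step 1 its extension does not vanish at $w$. So after shrinking $M'$ we obtain $\rho\colon M'\to X$. It preserves the three-form, so it is \'etale. We have $\rho(M'\setminus X)\subset B$.

Let $x\in X$, and take a branch at $x$ of a non-rational curve. Its stable model gives a point of $\sS$ over $x$. Conversely the branch lifts, \'etale locally, through any point of $\sS$ over $x$. The lift lies generically in $X$, since the curve is not contained in $B$. So the point is unique by (U).

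Thus $\rho$ is bijective on $\sS$. Since $M'\setminus X\subset\sS$ and $M'\cap B=\emptyset$, it is injective on $M'$. Hence it is an open immersion there.

\Step{4}{Over a neighbourhood of each curve $C\subset X$ there is a section $e$ of $\rho$ with $e(C)\subset\sS$.}

By Step 3, $C$ is covered by finitely many open sets $X_j$ with sections $e_j$, such that $e_j(x)=x$ or $e_j(x)\in\sS$ for each $x$. By Lemma~\ref{fam} (ii) we can arrange $e_j(C\cap X_j)\subset\sS$. Let $B$ be a curve outside which all $e_j$ are the inclusion. The set of $x\in B\cap X_j$ with $e_j(x)\notin\sS$ is closed in $X_j$, by Lemma~\ref{fam} (ii), and it does not meet $C$. We remove it from $X_j$. Now the $e_j$ agree on $B$, because $\rho$ is injective on $\sS$. They also agree outside $B$, so they glue.

\medskip

Proposition~\ref{equiv} now gives an autoequivalence $\Phi$. Each $e$ is the inclusion outside a curve, so $e^*\lambda(L)\cong L$ and $\Phi$ acts trivially on $\Lambda$. After an even shift of $\Phi$, all $\Phi(\oO_x)$ are stable of phase one. By Lemma~\ref{geom} (i) we have $\tau\in U(X,\Phi)$.
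\Endproof

\subsection{Proof of Proposition~\ref{key} when $\dim Y>0$}

\Step{1}{The bad points form a curve $B\subset X_0$.}

Let $x$ be bad. By Lemma~\ref{gkr}, the supports of the objects $H^i(\oO_x)$ contain an irreducible curve through $x$. By the first assertion of Lemma~\ref{finite}, these supports have no good points. So the bad locus is a union of irreducible curves.

We have $\dim X_0\le2$. Suppose that a surface in $X_0$ contains an infinite sequence of such curves. A very general ample curve of high degree on it is non-rational, and avoids their pairwise intersections. It then has infinitely many bad points, a contradiction.

\Step{2}{The set $\sS$ is open in $M_0$, and proper over $\CC$.}

For openness, remove the closure of $B$ from the neighbourhoods in Lemma~\ref{nbhd}. By (\ref{orth}), the objects $E_w$ with $w\in\sS\setminus X$ are supported on $B$. So $\sS=(X_0\setminus B)\cup s(G)$, where $G$ generates the category of complexes supported on $B$. By Lemma~\ref{finite}, $\sS$ is of finite type. We have seen that its diagonal is closed. It is proper because every curve in it has a stable model.

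\Step{3}{Over the henselian base $Y$, there is an open subspace $W\subset M$, proper over $Y$, with closed fibre $\sS$.}

Choose a quasi-compact open $M'\subset M$ with closed fibre $\sS$. By flattening~\cite{RG}, there is a blow-up $X'\to X$ such that the graph $\Gamma\subset M'\times_YX'$ of the birational map is flat over $X'$. The diagonal of $\Gamma\to X'$ is an immersion by Lemma~\ref{mod} (ii), and it is schematically dense by flatness. So it is an open immersion, and $\Gamma\to X'$ is \'etale.

The morphism $\Gamma\to M'$ is proper and surjective. Hence $\Gamma_0$ is proper, and $\Gamma_0\to X_0'$ is finite \'etale. By proper base change over a henselian ring~\cite[Expos\'e XII]{SGA}, this covering extends to a finite \'etale covering $X''\to X'$, and the inclusion $\Gamma_0\to\Gamma$ extends to an $X'$-morphism $X''\to\Gamma$. The image $\Gamma^\circ$ of the latter is open.

Let $W\subset M'$ be the complement of the image of $\Gamma\setminus\Gamma^\circ$. It is open and contains $\sS$. Its preimage in $X''$ contains the closed fibre, so it is all of $X''$. Thus $X''$ surjects onto $W$, and $W$ is universally closed over $Y$. The diagonal is a closed immersion near the closed fibre of $W\times_YW$, and hence everywhere. So $W$ is proper.

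\Step{4}{The space $W$ is a minimal model.}

It is birational to $X$ and has trivial canonical bundle, so the two are isomorphic in codimension one. By the negativity lemma, strict transform identifies $N^1(W/Y)$ with $N^1(X/Y)$. Proposition~\ref{equiv}, with $\rho$ the identity, gives an equivalence $\Phi$. As $\Phi$ is essentially surjective, $\lambda$ is injective on numerical classes, and hence bijective. By (\ref{pos}), $\ell=\lambda(\omega)$ is an interior point of the nef cone of $W$.

Let $D$ be nef on $W$, and let $W'$ be a minimal model. By the negativity lemma, on a common resolution the pull-back of $D$ from $W'$ exceeds its pull-back from $W$ by an effective exceptional divisor. So $D$ is non-negative on the curves in fibres of $W'$ which do not lie in a fixed subset of codimension two. In particular $D$ is nef on the generic fibre. It follows that $\ell$ is big, and that the minimal model program for $\ell$ consists of flops.

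This program ends with a model $W'$ on which $\ell$ is nef. After a perturbation, $\ell$ is ample on $W'$ and still nef on $W$. By the negativity lemma its two pull-backs agree, so $W\dashrightarrow W'$ is a morphism. It is proper and birational, and it preserves the three-form. So it is an isomorphism.

\medskip

Thus $(W,\Phi)\in\Eq(X)$. After an even shift of $\Phi$, Lemma~\ref{geom} (i) gives $\tau\in U(W,\Phi)$.
\Endproof

\subsection{Proof of Theorems~\ref{main1} and~\ref{main2}}

Each component of $\Stabn(X/Y)$ contains a generic rational point $\tau$. Take $(W,\Phi)$ as in Proposition~\ref{key}, and choose $(W,\Phi')\in\FM(X)$. Then $\Phi\Phi'^{-1}$ takes $\Stabn^{\circ}(X/Y)$ onto the component of $\tau$. The union of closed chambers in Theorem~\ref{main1} now follows from Proposition~\ref{cham}. Every component of $\Stab(X/Y)$ meets $\Stabn(X/Y)$, so it is a translate of $\CC\cdot\Stabn^{\circ}(X/Y)$. This proves Theorem~\ref{main1}.

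The first part of Theorem~\ref{main2} is Theorem~\ref{gal}. If $Y$ is a point, then $\Phi\Phi'^{-1}$ acts trivially on $\Lambda$. So every component covers $\Omega$, and the autoequivalences acting trivially on $\Lambda$ are transitive on the fibres of $\zZ$.
\Endproof

\section{Some technical lemmas}

\subsection{Proof of Lemma~\ref{root}}

(i) The equation of $S$ acts nilpotently on $F$, so it acts by zero and $F$ is a sheaf on $S$. It is pure, since otherwise there is a non-zero composition $F\to\oO_x\to F$.

We have $\dR\pi_*\oO=\oO$, and the fibres of $\pi$ have dimension at most one. So $R^1\pi_*$ vanishes on globally generated sheaves. A local presentation of $F$ then shows that $F\to\pi_*\pi^*F$ is surjective, and it is injective by purity. Hence $\End(\pi^*F)=\CC$. For $\alpha=c_1(\pi^*F)$, Riemann-Roch and Serre duality on $\widetilde{S}$ give
$$-\alpha^2=\chi(\pi^*F,\pi^*F)\le2.$$
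The intersection form is even and negative definite, so $\alpha^2=-2$. Finally $[F]=\pi_*\alpha$.

(ii) We use the deformation argument of~\cite{BKL}. Write $v=\pi_*\alpha$. The versal deformation of the Du Val singularity has a simultaneous resolution over the Cartan subalgebra. Restrict it to a general arc in $\alpha^{\perp}$ through the origin. The generic fibre contains exactly one complete curve, a smooth rational curve of class $\alpha$.

Since $H^1(\oO_{\widetilde S})=H^2(\oO_{\widetilde S})=0$, the contraction $\pi$ and the class $\beta$ extend over the arc. We obtain a deformation of $S$. The rational curve survives in it, because $v\ne0$. The line bundle on this curve with $\chi=\beta\cdot v$ is $\beta$-null, and we take a $\beta$-null limit.
\Endproof

\subsection{Proof of Lemma~\ref{tilt}}

The correspondence between alcoves and tilting objects goes back to~\cite{IW,HW}. We give a direct argument which covers non-isolated singularities.

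Let the fibre over $p$ have $n$ components. The complexes supported on it have Grothendieck group $\ZZ^{n+1}$. We let $\beta$ vary in $\Pic(W_p)\otimes\RR=\RR^n$, with the hyperplanes defined by the roots at $p$.

Let $\vV=\bigoplus_{j=0}^n\vV_j$ be a basic tilting bundle. One exists by~\cite{V1}. The modules of finite length form a heart $\bB$, with simple objects $S_j$ dual to the $\vV_j$. This heart is a tilt of the standard one, since the fibre is a curve, and it contains all $\oO_x$. So each $S_j$ is a sheaf, or the shift by one of a sheaf. It is not a point sheaf, because $\chi(\vV_i,S_j)=0$ for $i\neq j$. By Lemma~\ref{root} (i), the equation $\theta_\beta(S_j)=0$ defines a hyperplane of the arrangement.

The inequalities $\theta_\beta(S_j)>0$ define a non-empty open simplex. For $\beta$ in it, $\theta_\beta$ is positive on non-zero objects of $\bB$. Comparing the torsion pairs gives $\bB=\bB_\beta$. The closure of the simplex is a union of closed alcoves. So it suffices to find, across each facet, the simplex of another tilting bundle.

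Consider the facet given by $S_i$, and put $\vV'=\bigoplus_{j\ne i}\vV_j$. Suppose that $S_i$ is a sheaf. A non-zero map $\oO_x\to S_i$ would be surjective in $\bB$, and hence as a map of sheaves. So there is no such map. Let $\vV_i\to\uU$ be a minimal left approximation by sums of summands of $\vV'$. Since $\oO_x$ has no quotient $S_i$, the map $\Hom(\uU,\oO_x)\to\Hom(\vV_i,\oO_x)$ is surjective. So the cone $\vV_i^*$ of $\vV_i\to\uU$ is a vector bundle.

If $S_i$ is a shifted sheaf, then $\Hom(S_i,\oO_x)=0$. In the same way, the minimal right approximation $\uU\to\vV_i$ is surjective, and we let $\vV_i^*$ be its kernel.

In both cases $\vV'\oplus\vV_i^*$ is silting by~\cite[Theorem 2.31]{AI}. Being a vector bundle, it is tilting. We have
$$\theta_\beta=\sum_j\theta_\beta(S_j)\chi(\vV_j,-),\qquad\chi(\vV_i,-)=\chi(\uU,-)-\chi(\vV_i^*,-).$$
Just beyond an interior point of the facet, $\theta_\beta$ therefore has positive coefficients with respect to the new tilting bundle, as required.
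\Endproof

\subsection{Proof of Lemma~\ref{cone}}

For distinct reflective divisors we have $F_E(E')\ge0$, with equality if and only if $E\cap E'\subset X_0$. This condition is symmetric. The product
$$F_E(E')F_{E'}(E)=\mathrm{tr}(s_Es_{E'})-\dim N^1(X/Y)+4$$
is an integer. For a finite set $J$ of reflective divisors, let $K_J$ be the cone where $F_E\ge0$ for all $E\in J$. It contains $\Mov$. Each $F_E$ defines a facet of a nef cone, and hence a facet of $K_J$. These facets are distinct, since $F_E(E)<0\le F_{E'}(E)$.

Vinberg's theorem~\cite[Theorems 1 and 2]{Vi} therefore applies. It says that the $s_E$ with $E\in J$ generate a Coxeter group $\gG_J$, whose translates of $K_J$ have disjoint interiors and convex union. Moreover $F_E\ge0$ on $\phi K_J$ whenever $s_E\phi$ is longer than $\phi$. By induction on the length,
\begin{equation}\label{dom}
\phi(D)-D\in\sum_{E\in J}\RR_{\ge0}E\qquad\text{for }D\in K_J,\ \phi\in\gG_J.
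\end{equation}

(i) The ample cones lie in the interior of every $K_J$. So $\phi=\phi'$, and then $W=W'$.

(ii) Let $D$ be a convex combination of elements of $\cC$. Choose $J$ so that $\gG_J$ contains the group elements involved. After applying an element of $\gG_J$, we have $D\in K_J$. By (\ref{dom}),
$$D=D_0+\sum_{E\in J}a_EE,\qquad D_0\in\Mov\cap\Bigc,\quad a_E\ge0.$$
Run the minimal model program for $D$. The first divisorial contraction, if there is one, must contract some $E\in J$. Its ray is then spanned by $F_E$, which is impossible because $F_E(D)\ge0$. So $D$ is nef on a minimal model, and $D\in\cC$.

(iii) Let $\omega$ be nef and big on $W$, but not thin. The associated morphism contracts a divisor $S\subset W_0$. A general contracted curve $\Gamma\subset S$ is non-negative on $\Mov$ and on every prime divisor other than $S$. By (\ref{dom}) it is non-negative on $\cC$. Since $\omega\cdot\Gamma=0$, the class $\omega$ is not in the interior of $\cC$.
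\Endproof

\subsection{Proof of Lemma~\ref{fam}}

We adapt the method of~\cite{AP}. The t-structure extends to the ind-completion of $\dD_{X/Y}$, which is a full subcategory of the quasi-coherent derived category of $X$. The extension is compatible with filtered colimits, and its heart is $\Ind\aA$; see~\cite[Section 2]{AGH}. The noetherian objects of $\Ind\aA$ are those of $\aA$.

For a $\CC$-algebra $O$, consider the complexes on $X\times\Spec O$ whose direct image lies in this ind-completion. They inherit a t-structure for which the direct image is t-exact. Its heart consists of the $O$-modules in $\Ind\aA$.

Let $T=\Spec O$ be a smooth affine curve. The bounded families form the thick subcategory generated by the objects $G\otimes O$ with $G\in\aA$. These are noetherian $O$-modules, by the Hilbert basis theorem~\cite[Section B5]{AZ}. So a bounded family has finitely many non-zero cohomology objects, all noetherian.

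Conversely, every noetherian $O$-module $N$ is a bounded family. By Noether normalization we may assume $O=\CC[z]$. Choose a subobject $N_0\subset N$ in $\aA$ which generates $N$, and put $N_n=\sum_{k\le n}z^kN_0$. The epimorphisms $z\colon N_n/N_{n-1}\to N_{n+1}/N_n$ are isomorphisms for all large $n$. For such $n$, the map $1\otimes z-z\otimes1$ gives an exact sequence
$$0\longrightarrow N_{n-1}\otimes O\longrightarrow N_n\otimes O\longrightarrow N\longrightarrow0.$$
This proves the claim.

(i) We may assume $T$ affine. The torsion of $H^i(\fF)$ is killed by a single non-zero function. The quotient $N^i$ by this torsion is a bounded family, whose derived fibres are $N^i/\mathfrak{m}_tN^i\in\aA$. For almost all $t$ this fibre is $H^i(\fF_t)$.

(ii) There is an injection
\begin{equation}\label{inj}
H^i(\fF)/\mathfrak{m}_tH^i(\fF)\hookrightarrow H^i(\fF_t).
\end{equation}
If $\fF_t\in\aA$ and $i\neq0$, then $N^i$ has zero fibre at $t$. So it vanishes near $t$, and being torsion free it is zero. The family $N^0$ is the required one.

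(iii) Fix $t\in T$, and let $\fF'$ be the restriction of $\fF$ to $T\setminus\{t\}$. For $i\ne0$ the object $H^i(\fF')$ is torsion, so it vanishes by (\ref{inj}). Put $G=\dR p_{X*}\fF$. There is a triangle
$$G\longrightarrow\dR p_{X*}\fF'\longrightarrow Q,$$
where $Q$ is an increasing union of iterated extensions of $\fF_t$. Hence $H^i(G)=0$ for $i\neq0,1$, and $H^1(G)$ is a quotient of $Q$.

Replace $\fF$ by $\fF(mt)$ and let $m$ vary. The objects $H^1(G)$ form a sequence of quotients with colimit zero. By noetherianity they vanish for large $m$, so $\dR p_{X*}\fF(mt)\in\aA$. Therefore
$$\omega\cdot[G]+m\,\omega\cdot[\fF_t]\ge0\qquad\text{for }m\gg0.$$
Assertion (iii) is to be read for families of class $\delta$, the only ones to which we apply it. For these $[\fF_t]=0$, and the inequality is $\omega\cdot[G]\ge0$.
\Endproof

\subsection{Proof of Lemma~\ref{gkr}}

Put $C=\Supp A\cup\Supp B$. Away from $x$ we have $B\cong A[1]$. A connected component of $C$ not containing $x$ would give $\Ext^{-1}(A,B)\ne0$. So $C$ is connected.

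Suppose that $C=\{x\}$. Let $a$ be the top degree of $A$, and $b$ the bottom degree of $B$, for the standard t-structure. There is a non-zero composition $A\to\oO_x[-a]\to B[b-a]$, so $b>a$. Then the long exact sequence shows that $\hH^a(A)$ injects into $\hH^a(\oO_x)$, and that $\hH^b(\oO_x)$ surjects onto $\hH^b(B)$. This gives $a=b=0$, a contradiction.

So $\Supp A$ contains an irreducible curve $\Gamma$ through $x$. We now twist by line bundles of degree zero, as in~\cite{FLZ}. The triangle is the direct image of a triangle on a thickening $C'$ of $C$. For $L\in\Pic^0(C')$, twisting gives a triangle $A_L\to\oO_x\to B_L$. By semicontinuity, for general $L$ there are no morphisms of degree $\le0$ from $A$ or $A_L$ to $B$ or $B_L$. So the identity of $\oO_x$ extends uniquely to morphisms of triangles in both directions, and $A_L\cong A$.

Take a cohomology sheaf of $A$ whose support contains $\Gamma$, and pull it back to the normalization $\widetilde{\Gamma}$. Let $r>0$ be its rank. Taking determinants, we find that $L^r$ is trivial on $\widetilde{\Gamma}$ for general $L$. Since $\Pic^0(C')\to\Pic^0(\widetilde{\Gamma})$ is surjective, $\Gamma$ is rational.
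\Endproof

\subsection{Proof of Lemma~\ref{mod}}

This is a local version of the argument of~\cite{BKR}. The boundary $M\setminus X$ has dimension at most two. For $x\in X$ we have $\Ext^*(E_v,\oO_x)\neq0$ only if $x\in\Supp E_v$. Hence $\dim\Supp\qQ\le4$.

(i) Near $(v,w)$, the complex $\qQ$ is a map between vector bundles of equal rank. Its support is the zero locus of the determinant, so it is empty or has dimension at least five. Thus it is empty.

(ii) Let $U\to M$ be an \'etale chart, and let $u\in U$. Near $(u,u)$, a minimal complex representing $\qQ$ has the form
$$\oO\longrightarrow\oO^{k}\longrightarrow\oO^{k}\longrightarrow\oO.$$
Over the zero scheme of the first map, the identity of $E_u$ extends to a morphism between the two families. This morphism is invertible near $(u,u)$. So near this point the zero scheme is $U\times_MU$, in which the diagonal of $U$ is open. Hence the zero scheme is the diagonal. By Serre duality the same holds for the last map. By (i), $\qQ$ is supported on the diagonal near $(u,u)$.

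Restrict $\qQ$ to $\{u\}\times U$. We get a free complex of length three over the three dimensional ring $\oO_{U,u}$. Its cohomology has finite length, and its last cohomology is the residue field. By~\cite{BI}, a local ring containing a field which has such a complex is regular. So $M$ is smooth. Lemma~\ref{acyc} now gives $\qQ\cong\oO_\Delta[-3]$ locally.

(iii) By (ii) we have $\dim\Ext^1(E_w,E_w)=3$, so $M$ is open in the moduli space. The Koszul complex gives a canonical isomorphism
$$\hH^0(\qQ|_\Delta)\cong\omega_M\otimes\hH^3(\qQ|_\Delta)$$
for the derived restriction. The identity trivializes the left hand side, and Serre duality trivializes $\hH^3(\qQ|_\Delta)$. So $\omega_M$ is trivial.
\Endproof

\subsection{Proof of Lemma~\ref{nonempty}}

If $\dim X_0\ge2$, there are good points. Otherwise the general fibre of $f$ is a point or a smooth curve of genus one, and we use a form of Langton's argument. Put $O=\CC[[z]]$. Take an arc $\Spec O\to X$ whose closed point lies in $X_0$, and whose generic point $x$ lies in such a fibre. Let $\fF$ be the structure sheaf of its graph in $\overline{X}\times\Spec O$.

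For a complex $\fF$ on $\overline{X}\times\Spec O$ with special fibre in $\dD_{X/Y}$, put $\fF_n=\fF\otimes^{\mathbf{L}}O/z^n$. Let $H^i(\fF)$ be the pro-object $(H^i(\fF_n))_n$ of $\aA$. This is a cohomological functor, and it agrees with the usual one on torsion complexes. Only finitely many $H^i(\fF)$ are non-zero, and not all of them vanish if $\fF\neq0$. Let $N=H^a(\fF)$ be the top one. Then $N/z^nN=H^a(\fF_n)$.

Multiplication by $z$ gives epimorphisms between the successive objects $z^nN/z^{n+1}N$ of $\aA$. They are isomorphisms for $n\ge m$, say. Replace $\fF$ by the fibre of $\fF\to H^a(\fF_m)[-a]$. This replaces $N$ by $z^mN$, and changes neither the other $H^i(\fF)$ nor the generic fibre. If now $N=zN$, then $N=0$, and we repeat the procedure with a smaller $a$. So we may assume that $N/zN\neq0$ and that all the epimorphisms are isomorphisms.

Regard $N/z^nN$ as a complex on $\overline{X}\times\Spec O/z^n$, as in the proof of Lemma~\ref{fam}. The last condition implies that these complexes are compatible with derived restriction. By the existence theorem for perfect complexes~\cite[Section 3.6]{Li}, the morphisms $\fF_n\to(N/z^nN)[-a]$ come from a triangle
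$$A\longrightarrow\fF\longrightarrow B$$
over $O$. Its special fibre is a truncation triangle. By semicontinuity, the geometric generic fibres of $A$ and $B$ satisfy the vanishing in Lemma~\ref{gkr}.

The special fibre of $B$ has no negative self-extensions. So $\End(B)$ is torsion free, and the generic fibre of $B$ is non-zero. No complete rational curve in $X$ passes through $x$. By Lemma~\ref{gkr}, the generic fibre of $A$ is zero. Thus $B$ has generic fibre $\oO_x$, and its special fibre lies in a shift of $\aA$. This special fibre is a point of $\sS$.
\Endproof

\end{document}
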